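\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\had}{\mathsf{had}}
\newcommand{\cdeg}{\mathsf{cdeg}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Agr}{\mathsf{Agr}}
\newcommand{\Aff}{\mathsf{Aff}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calS}{{\cal S}}
\newcommand{\calM}{{\cal M}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Hardness of approximation for the Hadwiger number\\ and related problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hadwiger number of a graph is the order of its largest clique minor. It plays for minor-closed classes the role that the Euler genus plays for surfaces. An $O(\sqrt n)$-approximation has been known since 2007, while to our knowledge the only negative result excludes a polynomial-time approximation scheme. For the Euler genus of bounded-degree graphs and for several related parameters, early guarantees of the form $\OPT^{O(1)}\log^{O(1)}n$ were later replaced by subpolynomial approximation ratios. We show that, under standard assumptions, no such ratio is possible for the Hadwiger number of general graphs.

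We prove that approximating the Hadwiger number within any constant is NP-hard. A ratio of $2^{(\log n)^{1-\gamma}}$ is impossible unless NP has quasi-polynomial-time algorithms, and a ratio of $n^{c/\log\log n}$, for some $c>0$, is impossible under the Exponential Time Hypothesis. Under its gap version, every polynomial-time algorithm loses a polynomial factor. The same bounds hold for the contraction degeneracy and for the maximum density of a minor or a shallow minor. All of them follow from one deterministic construction.
\end{abstract}

\section{Introduction}

A \emph{$K_t$ minor} in a graph $G$ is a family of $t$ disjoint connected vertex sets, called \emph{branch sets}, with an edge between every two of them. The \emph{Hadwiger number} $\had(G)$ is the largest $t$ for which $G$ has a $K_t$ minor. Planar graphs have Hadwiger number at most $4$, graphs of Euler genus $g$ have Hadwiger number $O(1+\sqrt g)$, and a minor-closed class is proper exactly when the Hadwiger number is bounded on it. Algorithms for planar and surface-embedded graphs are often extended to this setting, and their guarantees are then expressed in terms of $\had(G)$.

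The parameters that measure distance from planarity are NP-hard to compute, and for a long time little was known about approximating them. Chekuri and Sidiropoulos \cite{CS13} gave a unified treatment of Euler genus, orientable genus, crossing number, and planar edge and vertex deletion. On bounded-degree graphs their algorithms return solutions of value $\OPT^{O(1)}\log^{O(1)}n$. Chuzhoy \cite{Chu11} had earlier obtained such a bound for the crossing number. Kawarabayashi and Sidiropoulos \cite{KS15} removed the degree restriction for Euler genus.

The polynomial dependence on $\OPT$ turned out to be avoidable in several of these cases. Euler genus has a polylogarithmic approximation on bounded-degree graphs \cite{KS19}. Planar vertex deletion has a polylogarithmic approximation in quasi-polynomial time \cite{KS17}. Crossing number has a subpolynomial approximation on low-degree graphs \cite{CT22}. It is natural to ask whether this progress extends from surfaces to excluded minors, particularly now that the bounds in the graph minor structure theorem are known to be polynomial \cite{GSW25}.

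Deciding whether $\had(G)\ge t$ is fixed-parameter tractable \cite{RS95}. It is NP-complete when $t$ is part of the input \cite{Epp09}, and requires time $n^{\Omega(n)}$ under the Exponential Time Hypothesis (ETH) \cite{FLMSZ21}. Alon, Lingas and Wahl\'en \cite{ALW07} gave an $O(\sqrt n)$-approximation. Wahl\'en \cite{Wah09} proved that there is no polynomial-time approximation scheme unless P${}={}$NP. We know of no stronger inapproximability result, so even a small constant ratio was consistent with previous work. Moreover, if the branch sets are not required to be connected, the problem has an $O(\sqrt{\log n})$-approximation \cite{HKRS07}.

\paragraph{Our results.}
We show that the Hadwiger number is hard to approximate within almost polynomial factors. The bounds apply even to algorithms that only estimate the value. The complexity assumptions are recalled in Section~\ref{sec:prelim}.

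\begin{theorem}[Main result]\label{thm:main}
The following hold for approximating $\had(G)$ on $n$-vertex graphs.
\begin{description}
\item{(1)} Approximation within any constant factor is NP-hard.
\item{(2)} For every fixed $0<\gamma<1$, there is no polynomial-time $2^{(\log n)^{1-\gamma}}$-approximation, unless every problem in NP can be solved in deterministic quasi-polynomial time.
\item{(3)} There is $c>0$ such that there is no polynomial-time $n^{c/\log\log n}$-approximation, unless ETH fails.
\item{(4)} Assume Gap-ETH. For every $C$ there is $\alpha>0$ such that there is no $n^{\alpha}$-approximation running in time $O(n^C)$. In particular, there is no polynomial-time $n^{o(1)}$-approximation.
\end{description}
\end{theorem}

\begin{remark}
An algorithm in the format of \cite{CS13} would take $G$ and $t$, and either find a $K_t$ minor or correctly decide that $\had(G)<t^{a}\log^{O(1)}n$. Trying every $t$ gives an approximation ratio of $n^{a-1}\log^{O(1)}n$. Part (2) therefore excludes $a=1$, and part (4) bounds $a$ away from $1$ for every fixed polynomial running time. Under Gap-ETH, a polynomial loss in $\OPT$ is thus inherent in the problem.
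\end{remark}

Parts (1)--(3) are consequences of a single reduction, whose size and gap match those of the standard parallel-repetition reduction to Label Cover.

\begin{theorem}[Gap reduction]\label{thm:gap}
There is a deterministic algorithm that takes a 3-CNF formula $\phi$ with $m\ge2$ clauses and an integer $r\ge1$, runs in time $m^{O(r)}$, and outputs a graph $G$ and an integer $T$ with the following properties.
\begin{description}
\item{(1)} If $\phi$ is satisfiable, then $G$ has a $K_T$ minor whose branch sets have radius at most one.
\item{(2)} If $\phi$ is unsatisfiable, then $\had(G)<T/2^r$.
\end{description}
\end{theorem}

\paragraph{Further applications.}
The \emph{contraction degeneracy} $\cdeg(G)$ is the largest minimum degree of a minor of $G$. It is used as a lower bound in treewidth computations \cite{BWK06}. The parameter $\nabla_i(G)$ is the largest value of $|E(J)|/|V(J)|$ over minors $J$ whose branch sets have radius at most $i$. These parameters define the classes of bounded expansion \cite{NO12}, and $\nabla_\infty(G)$ is the maximum density of an arbitrary minor.

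\begin{corollary}[Related parameters]\label{cor:related}
Theorem~\ref{thm:main} also holds for $\cdeg(G)$, and for $\nabla_i(G)$ for each $i\in\{1,2,\ldots\}\cup\{\infty\}$.
\end{corollary}

\subsection{Overview of the reduction}

A $K_t$ minor needs $\binom t2$ distinct pairs of adjacent branch sets. Conversely, average degree $t$ forces a clique minor of order $\Omega(t/\sqrt{\log t})$ \cite{Kos84,Tho84}. To obtain a large gap we must therefore ensure that, in the negative case, \emph{every} minor is sparse. The graph has the same number of edges in both cases. So in the negative case almost all of its edges have to be wasted on repeating a small set of pairs.

\paragraph{Choosing labels by contraction.}
Our graph has $T$ special vertices, called \emph{roots}, and many small \emph{gadgets}. Each gadget is a copy of the constraint graph of a two-variable constraint system. A gadget vertex is adjacent to one root for each of its possible labels, and contracting it into a root selects that label. Each constraint edge then joins two roots. We want satisfied constraints to produce all pairs of roots, about once each, while violated constraints produce only pairs from one fixed sparse set.

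\paragraph{Making wrong choices worthless.}
We encode labels as strings over a finite field, so that compatible labels differ in every position and badly incompatible labels agree in many positions. Roots are named by strings too. Different gadgets attach to the roots through different coordinatewise affine maps. Two strings that differ everywhere are sent by these maps to every pair of names exactly once. Positions of agreement, in contrast, survive every map, and few pairs of names agree in many positions.

This step is inspired by the construction of Alon, Moitra and Sudakov \cite{AMS12} of nearly complete graphs that decompose into large induced matchings, in the tradition of Ruzsa and Szemer\'edi \cite{RSz78}. They also use agreement between strings to confine the unwanted pairs to a sparse set.

\paragraph{Branch sets that wander.}
A branch set may spread through a gadget, and so make two roots adjacent although their variables share no constraint. We therefore need soundness for all pairs of variables, adjacent or not. Each variable receives a fixed \emph{address}, which is another string. Adjacent variables have addresses that differ everywhere, and variables that are far from adjacent have addresses with many agreements. We select a small family of maps on the addresses in advance. The pairs that this family misses do not depend on the unknown solution, so we can add them to the graph as ordinary edges. This gives a complete minor in the positive case, with no logarithmic loss, which is needed for part (1) of Theorem~\ref{thm:main}.

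\paragraph{Discussion.}
Two questions remain open. First, we do not prove NP-hardness for a fixed polynomial factor. With our construction this would require a two-query PCP with polynomial alphabet and polynomially small soundness, as in the sliding scale conjecture \cite{BGLR93}. Second, our roots have large degree, so the results say nothing about bounded-degree graphs.

\subsection{Organization}
Section~\ref{sec:prelim} collects notation and the known results that we use. Section~\ref{sec:norm} defines string systems and shows how to normalize them. Section~\ref{sec:reduction} states three lemmas and derives all our results from them. The first lemma turns a string system into a graph and is proved in Section~\ref{sec:graph}. The other two construct string systems from formulas and are proved in Sections~\ref{sec:sparse} and~\ref{sec:dense}.

\section{Preliminaries}\label{sec:prelim}

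Graphs and their minors are simple. We write $\log$ for the binary logarithm and $H(\cdot)$ for the binary entropy function. An \emph{$f$-approximation} for a parameter with value $h$ outputs a number between $h/f$ and $h$. Note that $\had(G)\le\cdeg(G)+1$.

We use the following form of the union bound. Suppose that each of $y$ independent events has probability at most $p$. Let $x>0$ and $\theta\le1$ satisfy $eyp/x\le\theta$. Then
\begin{equation}\label{eq:tail}
\Pr[\text{at least $x$ of the events occur}]\le\binom{y}{\lceil x\rceil}p^{\lceil x\rceil}\le\theta^{x}.
\end{equation}

\paragraph{Strings.}
Let $q$ be a prime. For $x,x'\in\F_q^j$, let $\Agr(x,x')=\{i:x_i=x'_i\}$. Let $\Aff_j$ be the set of the $q^{2j}$ maps $f:\F_q^j\to\F_q^j$ of the form $f(x)_i=a_i+b_ix_i$, where $b_i=0$ is allowed.

\begin{lemma}\label{lem:affine}
Let $x,x'\in\F_q^j$.
\begin{description}
\item{(1)} For every $f\in\Aff_j$ we have $\Agr(x,x')\subseteq\Agr(f(x),f(x'))$.
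\item{(2)} If $\Agr(x,x')=\emptyset$, then $f\mapsto(f(x),f(x'))$ is a bijection from $\Aff_j$ to $\F_q^j\times\F_q^j$.
\end{description}
\end{lemma}
\begin{proof}
Part (1) is immediate. For (2), an affine function of one variable is uniquely determined by its values at two distinct points, and these values can be prescribed freely.
\end{proof}

\paragraph{Formulas and games.}
A 3-CNF formula is \emph{regular} if every clause has three distinct variables and every variable occurs in exactly five clauses. It is \emph{$\eta$-unsatisfiable} if every assignment violates at least an $\eta$ fraction of the clauses. A variable of a regular formula shares clauses with at most ten others. We can therefore greedily give each variable $v$ a \emph{color} $\kappa(v)\in\{1,\ldots,11\}$ so that the variables of each clause have distinct colors.

\begin{theorem}[PCP theorem \cite{ALMSS98}, in the form of Feige \cite{Fei98}]\label{thm:pcp}
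There are a constant $\eta>0$ and a polynomial-time reduction that maps satisfiable 3-CNF formulas to satisfiable regular formulas, and unsatisfiable ones to $\eta$-unsatisfiable regular formulas.
\end{theorem}

In the \emph{clause--variable game}, a pair $(C,v)$ with $v$ a variable of the clause $C$ is chosen uniformly. One player sees $C$ and answers with an assignment to its variables that satisfies it. The other sees $v$ and answers with a bit. They win if their answers give $v$ the same value. In the $\ell$-fold repetition they receive $\ell$ independent questions at once and must win in every coordinate.

\begin{theorem}[Raz \cite{Raz98}]\label{thm:raz}
For every $\eta>0$ there is $c_\eta>0$ such that, for every $\eta$-unsatisfiable regular formula and every $\ell$, each strategy wins the $\ell$-fold repeated clause--variable game with probability at most $2^{-c_\eta\ell}$.
\end{theorem}

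ETH asserts that satisfiability of 3-CNF formulas with $m$ clauses cannot be decided in time $2^{o(m)}$ \cite{IPZ01}. Gap-ETH \cite{Din16,MR17} asserts that, for some $\delta,\eta>0$, satisfiable formulas cannot be distinguished from $\eta$-unsatisfiable ones in time $O(2^{\delta m})$. The standard gap-preserving reductions to regular formulas have linear size \cite{PY91,Fei98}. After changing $\delta$ and $\eta$, we may therefore use Gap-ETH for regular formulas, with $m$ replaced by the number of variables.

\section{String systems and normalization}\label{sec:norm}

All our reductions pass through the following constraint problem.

\begin{definition}[String system]
A \emph{string system} $\calS$ consists of a bipartite graph $(A,B,E)$ with $E\ne\emptyset$, a prime $q$, and integers $k\ge0$ and $d\ge1$. Each $u\in V=A\cup B$ has an \emph{address} $s(u)\in\F_q^k$ and a nonempty \emph{list} $L(u)\subseteq\F_q^d$. We require $\Agr(s(u),s(v))=\emptyset$ for every $uv\in E$. The \emph{size} of the system is $|\calS|=|V|q^{k+d}$.

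A \emph{labeling} $\sigma$ chooses $\sigma(u)\in L(u)$ for every $u\in V$. It is \emph{perfect} if $\Agr(\sigma(u),\sigma(v))=\emptyset$ for every $uv\in E$. The \emph{word} of $u$ under $\sigma$ is the concatenation $s(u)\sigma(u)\in\F_q^{k+d}$.
\end{definition}

A family $\calM$ of subsets of $\{1,\ldots,k+d\}$ is \emph{increasing} if it is closed under taking supersets. Let $\mu(\calM)$ be the probability that $\calM$ contains a random set that includes each position independently with probability $1/q$. This random set is distributed as the agreement set of two independent uniform strings.

\begin{definition}[Soundness]
Given $\calM$ and a labeling $\sigma$, a pair $(u,v)\in A\times B$ is \emph{useful} if the agreement set of the words of $u$ and $v$ is not in $\calM$. The system is \emph{$\eps$-sound} if there is an increasing family $\calM$ with $\mu(\calM)\le\eps$ such that every labeling has at most $\eps|E|$ useful pairs.
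\end{definition}

We stress that a useful pair need not be an edge. The family $\calM$ appears only in the analysis, and no algorithm has to know it. Throughout, $\eps=2^{-\rho}$ for an integer $\rho\ge1$.

Our graph will have edges that correspond to labels, and we need them to be few compared with the edges that correspond to constraints.

\begin{definition}[Normalized system]
A system is \emph{$\eps$-normalized} if $|V|\ge1/\eps$ and $\sum_{u\in V}|L(u)|\le\eps|E|$.
\end{definition}

\begin{lemma}\label{lem:norm}
Given $\calS$ and $\eps$, we can compute in time $(|\calS|/\eps)^{O(1)}$ an $\eps$-normalized system $\calS'$ of size at most $|\calS|^2/\eps$. If $\calS$ has a perfect labeling, then so does $\calS'$. If $\calS$ is $\eps$-sound, then so is $\calS'$.
\end{lemma}
\begin{proof}
Let $M=|V|q^d/\eps$. Replace every vertex by $M$ copies with the same address and list, and every edge by the $M^2$ edges between the copies of its ends. There are now at least $1/\eps$ vertices. The total size of the lists is at most $M|V|q^d=\eps M^2$, and the number of edges is $M^2|E|\ge M^2$. Perfect labelings extend to the copies.

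Suppose that $\calM$ witnesses the soundness of $\calS$, and that a labeling of $\calS'$ has $Y$ useful pairs with respect to $\calM$. Choose one copy of each vertex independently and uniformly. This gives a labeling of $\calS$ with $Y/M^2$ useful pairs in expectation. Hence $Y\le\eps M^2|E|$.
\end{proof}

\section{The reduction}\label{sec:reduction}

The next lemma is the core of the paper. We state it here, together with two constructions of string systems, and give the three proofs in the subsequent sections.

\begin{lemma}[Building the graph]\label{lem:graph}
Given a string system $\calS$ and $\eps=2^{-\rho}$, we can compute deterministically, in time $(|\calS|/\eps)^{O(1)}$, a graph $G$ and an integer $T\ge1/\eps$ with the following properties.
\begin{description}
\item{(1)} If $\calS$ has a perfect labeling, then $G$ has a $K_T$ minor whose branch sets have radius at most one.
\item{(2)} If $\calS$ is $\eps$-sound, then $\cdeg(G)\le5\eps^{1/3}T$. Consequently $\had(G)\le6\eps^{1/3}T$.
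\end{description}
\end{lemma}

\begin{lemma}[A sparse system]\label{lem:sparse}
Given a 3-CNF formula $\phi$ with $m\ge2$ clauses and an integer $\rho\ge1$, we can compute in time $m^{O(\rho)}$ a string system of size $m^{O(\rho)}$. It has a perfect labeling if $\phi$ is satisfiable, and it is $2^{-\rho}$-sound otherwise.
\end{lemma}

\begin{lemma}[A dense system]\label{lem:dense}
Fix $0<\eta\le1$. For every integer $K\ge2$ there are a constant $c_K>0$ and an algorithm with the following property. Given a regular formula $\phi$ on $N$ variables, with $N$ sufficiently large, it either correctly decides that $\phi$ is unsatisfiable, or outputs a string system $\calS$ and an integer $\rho\ge c_KN$ such that:
\begin{description}
\item{(1)} If $\phi$ is satisfiable, then $\calS$ has a perfect labeling.
\item{(2)} If $\phi$ is $\eta$-unsatisfiable, then $\calS$ is $2^{-\rho}$-sound.
\end{description}
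The running time and $2^\rho|\calS|$ are at most $2^{O(N\log K/K)}$, where the hidden constant depends only on $\eta$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Apply Lemma~\ref{lem:sparse} and then Lemma~\ref{lem:graph}, with $\rho=3(r+3)$. If $\phi$ is unsatisfiable, then $\had(G)\le 6\cdot2^{-r-3}\,T<T/2^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By adding isolated vertices, we may assume that the graph in Theorem~\ref{thm:gap} has exactly $n=m^{C_1r}$ vertices, for an absolute integer constant $C_1$. A polynomial-time approximation with ratio at most $2^r$ on this graph decides satisfiability in time $m^{O(r)}$. Part (1) follows by taking $r$ constant.

For (2), take $r=\lceil(\log m)^{1/\gamma}\rceil$. Then $\log n\le C_1r^{1+\gamma}$, so $(\log n)^{1-\gamma}\le C_1r^{1-\gamma^2}\le r$ for large $m$. The running time $m^{O(r)}$ is quasi-polynomial.

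For (3), take $r=\lceil\sqrt m\,\rceil$ and $c=1/(2C_1)$. Since $\log\log n\ge\log r\ge\frac12\log m$, we have $n^{c/\log\log n}\le2^{2cC_1r}=2^r$. The running time is $2^{O(\sqrt m\log m)}=2^{o(m)}$.

For (4), let $\delta,\eta$ be the constants of Gap-ETH for regular formulas, and assume $C\ge1$. Lemmas~\ref{lem:dense} and~\ref{lem:graph} produce a graph $G$ in time at most $2^{C_2N\log K/K}$, where $C_2$ depends only on $\eta$. The number $n$ of vertices obeys the same bound. Choose $K$ so that $CC_2\log K/K<\delta$, and put $\alpha=c_K/(4C_2)$. For large $N$,
\[
n^\alpha\le2^{c_KN/4}<2^{\rho/3}/6 .
\]
An $n^\alpha$-approximation thus distinguishes $\had(G)\ge T$ from $\had(G)\le6\cdot2^{-\rho/3}T$. If it runs in time $O(n^C)$, the whole procedure takes time $O(2^{\delta N})$, contradicting Gap-ETH.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:related}]
In case (1) of Lemma~\ref{lem:graph}, each of these parameters is at least $(T-1)/2\ge T/4$. Each is always at most $\cdeg(G)$, because a graph $J$ has a subgraph of minimum degree at least $|E(J)|/|V(J)|$. The gap in Lemma~\ref{lem:graph} therefore shrinks by at most a factor of $4$. The preceding proofs apply with $\rho=3(r+5)$ for parts (1)--(3), and with the same $\alpha$ for part (4).
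\end{proof}

\section{Building the graph}\label{sec:graph}

This section proves Lemma~\ref{lem:graph}. By Lemma~\ref{lem:norm} we may assume that $\calS$ is $\eps$-normalized. Put $P=|V|\ge1/\eps$, identify $V$ with $\Z_P$, and let
\[
\Lambda=\Z_P\times\Z_P\times\F_q^k .
\]
We first place copies of the constraint graph on $\Lambda$, so that they cover almost all pairs with little overlap.

\begin{definition}[Placement]
A \emph{placement} is a tuple $\lambda=(c_1,c_2,c_3,c_4,f)\in\Z_P^4\times\Aff_k$. We regard it as the map $V\to\Lambda$ given by
\[
\lambda(u)=(c_1,\;c_2+u,\;f(s(u)))\quad(u\in A),\qquad
\lambda(v)=(c_3,\;c_4+v,\;f(s(v)))\quad(v\in B).
\]
It \emph{covers} the ordered pairs $(\lambda(u),\lambda(v))$ with $u\in A$, $v\in B$ and $uv\in E$.
\end{definition}

The first coordinate is constant on each side, and the second makes $\lambda$ injective on each side.

\begin{lemma}[Covering almost all pairs]\label{lem:cover}
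In time polynomial in $|\Lambda|$ and $\rho$, we can compute a set $F$ of placements such that $|F|\cdot|E|\le2\rho|\Lambda|^2$, and at most $\eps|\Lambda|^2$ pairs in $\Lambda\times\Lambda$ are covered by no member of $F$.
\end{lemma}
\begin{proof}
There are $|\Lambda|^2$ placements. Fix an edge $uv$. Its ends have addresses that differ everywhere, so by Lemma~\ref{lem:affine}(2) the pair $(\lambda(u),\lambda(v))$ is uniform in $\Lambda\times\Lambda$ when $\lambda$ is uniform. A placement is injective on each side, so it sends distinct edges to distinct pairs. In particular $|E|\le|\Lambda|^2$.

It follows that, for any $Y\subseteq\Lambda\times\Lambda$, a uniform placement covers $|E||Y|/|\Lambda|^2$ members of $Y$ in expectation. Repeatedly add to $F$ a placement that covers the most pairs not yet covered. Each step multiplies the number of uncovered pairs by at most $1-|E|/|\Lambda|^2$. After $\rho\lceil|\Lambda|^2/|E|\rceil\le2\rho|\Lambda|^2/|E|$ steps, at most $e^{-\rho}|\Lambda|^2\le\eps|\Lambda|^2$ remain.
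\end{proof}

\begin{definition}[The graph $G$]
The \emph{roots} are the elements of $\Lambda\times\F_q^d$, and $T=|\Lambda|q^d$ is their number. For every $g=(\lambda,f')\in F\times\Aff_d$ there is a \emph{gadget} with vertices $[g,u]$, $u\in V$. For $x\in L(u)$, write
\[
y_g(u,x)=(\lambda(u),f'(x)),
\]
which is a root. The vertices of $G$ are the roots and the gadget vertices. There are three kinds of edges.
\begin{description}
\item{(i)} A \emph{constraint edge} joins $[g,u]$ to $[g,v]$ for every $g$ and every $uv\in E$.
\item{(ii)} A \emph{label edge} joins $[g,u]$ to $y_g(u,x)$ for every $g$, $u$ and $x\in L(u)$.
\item{(iii)} A \emph{filler edge} joins distinct roots $(p,z)$ and $(p',z')$ whenever $(p,p')$ is covered by no member of $F$.
\end{description}
\end{definition}

Let $\Gamma=|F|q^{2d}$ be the number of gadgets. By Lemma~\ref{lem:cover},
\begin{equation}\label{eq:gadgets}
\Gamma\cdot|E|\le2\rho T^2 .
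\end{equation}
Also $1/\eps\le T=P^2q^{k+d}\le|\calS|^2$. So $G$ can be constructed within the stated time.

\begin{proof}[Proof of Lemma~\ref{lem:graph}(1)]
Let $\sigma$ be a perfect labeling. Contract every gadget vertex $[g,u]$ into its neighbor $y_g(u,\sigma(u))$. This gives $T$ disjoint branch sets of radius at most one.

Consider distinct roots $(p,z)$ and $(p',z')$. If $(p,p')$ is not covered, they are joined by a filler edge. Otherwise $(p,p')=(\lambda(u),\lambda(v))$ for some $\lambda\in F$ and $uv\in E$. The labels $\sigma(u)$ and $\sigma(v)$ differ everywhere, so Lemma~\ref{lem:affine}(2) gives $f'\in\Aff_d$ with $f'(\sigma(u))=z$ and $f'(\sigma(v))=z'$. For $g=(\lambda,f')$, the constraint edge between $[g,u]$ and $[g,v]$ joins the two branch sets.
\end{proof}

For the second part, we first consider minors that have one root in each branch set. A \emph{cell family} is a family of disjoint connected vertex sets of $G$, called \emph{cells}, each containing exactly one root. Two roots \emph{touch} if they lie in different cells and some edge of $G$ joins these cells.

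\begin{lemma}[Few pairs touch]\label{lem:touch}
If $\calS$ is $\eps$-sound, then for every cell family at most $7\rho\eps T^2$ unordered pairs of roots touch.
\end{lemma}
\begin{proof}
Let $\calM$ witness soundness. View a root as an element of $\Z_P\times\Z_P\times\F_q^{k+d}$. Call two roots \emph{similar} if their first coordinates are equal, or if the agreement set of their last $k+d$ coordinates belongs to $\calM$. Two independent uniform roots are similar with probability at most $1/P+\mu(\calM)\le2\eps$. So there are at most $2\eps T^2$ similar pairs.

Every edge of $G$ makes at most one pair touch. There are at most $\eps T^2$ filler edges. By normalization and \eqref{eq:gadgets}, there are at most $\Gamma\eps|E|\le2\rho\eps T^2$ label edges. It remains to count the pairs that are not similar and that touch through a constraint edge.

Fix a gadget $g=(\lambda,f')$. Call a root $y$ \emph{active} if its cell contains a vertex of this gadget. Take a path inside the cell from such a vertex to $y$. The path contains no other root, and there are no edges between different gadgets. Its last vertex before $y$ is therefore $[g,u_y]$ for some $u_y\in V$, and its last edge is a label edge. Thus
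\[
y=y_g(u_y,x_y)\qquad\text{for some }x_y\in L(u_y).
\]
The cell of $y$ contains $[g,u_y]$, and cells are disjoint. Hence distinct active roots $y$ have distinct vertices $u_y$. We can therefore define a labeling $\sigma_g$ by setting $\sigma_g(u_y)=x_y$ for all active $y$, and labeling the other vertices arbitrarily.

Two roots $y,y'$ that touch through a constraint edge of $g$ are both active. Suppose that they are not similar. Their first coordinates differ, so $u_y$ and $u_{y'}$ lie on different sides of the bipartite graph. The last $k+d$ coordinates of $y$ and $y'$ are obtained from the words of $u_y$ and $u_{y'}$ under $\sigma_g$ by applying one and the same map in $\Aff_{k+d}$. By Lemma~\ref{lem:affine}(1), and because $\calM$ is increasing, the agreement set of these two words is not in $\calM$. So $u_y$ and $u_{y'}$ form a useful pair for $\sigma_g$.

By soundness, the gadget $g$ accounts for at most $\eps|E|$ such pairs of roots. By \eqref{eq:gadgets}, all gadgets together account for at most $2\rho\eps T^2$. Adding the four bounds gives $(3+4\rho)\eps T^2\le7\rho\eps T^2$.
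\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:graph}(2)]
Let $J$ be a minor of $G$ with minimum degree $D$, and fix its branch sets.

Suppose first that some branch set contains no root. It is connected, so it lies inside one gadget. That gadget has $P$ vertices and is adjacent to at most $Pq^d$ roots. Therefore
\[
D\le2Pq^d\le2T/P\le2\eps T .
\]

Otherwise, take a spanning tree of each branch set. As long as some component of the resulting forest contains two roots, delete an edge of the path between them. The final components form a cell family. Every edge of $J$ gives a touching pair of roots, and distinct edges give distinct pairs. Since $J$ has at least $D^2/2$ edges, Lemma~\ref{lem:touch} yields $D^2\le14\rho\eps T^2$. For all integers $\rho\ge1$ we have $\rho\eps^{1/3}=\rho2^{-\rho/3}\le1.6$. Hence $D^2\le25\eps^{2/3}T^2$.

In both cases $D\le5\eps^{1/3}T$. Finally, $\eps T\ge1$ gives $\had(G)\le\cdeg(G)+1\le6\eps^{1/3}T$.
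\end{proof}

\section{Computing a sparse string system}\label{sec:sparse}

We now prove Lemma~\ref{lem:sparse}. The system encodes the repeated clause--variable game. The additional work, compared with the usual reduction to Label Cover, lies in controlling pairs of questions that are never asked together.

Apply Theorem~\ref{thm:pcp}. We obtain a regular formula that is either satisfiable or $\eta$-unsatisfiable. Let $N=m^{O(1)}$ be its total number of clauses and variables, and let $E_0$ be the set of incident clause--variable pairs. With $c_\eta$ from Theorem~\ref{thm:raz}, fix a rational constant $0<\beta<1/4$ such that
\begin{equation}\label{eq:beta}
2H(\beta)+2\beta\le c_\eta(1-2\beta).
\end{equation}
Fix a prime $q\ge\max\{88e,\,22e/\beta\}$, and put $\ell=\lceil(\rho+1)/\beta\rceil$. By taking disjoint copies of the formula, we may assume that $e\log N\le\beta N$.

\paragraph{A code for the variables.}
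Let $w=4\lceil2\log N\rceil$. Give each variable $v$, and one extra symbol $\bot$, a codeword $\pi(v)\in\{0,1\}^w$, so that any two codewords differ in at least $w/4$ positions. Greedy selection does this in time $N^{O(1)}$. Indeed, each chosen word excludes at most $2^{H(1/4)w}\le2^{0.82w}$ words, and $2^{0.18w}\ge N$.

For a clause $C$ and a color $a$, let $v_a(C)$ be the variable of $C$ that has color $a$, or $\bot$ if there is none.

\paragraph{Address blocks.}
An address block has $11w$ positions $(a,i)$, where $a$ is a color and $1\le i\le w$. The block of a clause $C$ has symbol $\pi(v_a(C))_i$ in position $(a,i)$. The block of a variable $v$ has symbol $1-\pi(v)_i$ in position $(\kappa(v),i)$, and symbol $2$ in all other positions.

These two blocks agree exactly in the positions $(\kappa(v),i)$ for which $\pi(v_{\kappa(v)}(C))_i\ne\pi(v)_i$. So they differ everywhere if $v$ occurs in $C$, and they agree in at least $w/4$ positions otherwise.

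\paragraph{Label blocks.}
A label block has one position for each color. A satisfying assignment of a clause $C$ is encoded by writing the value of $v_a(C)$ in position $a$, or $0$ if $v_a(C)=\bot$. A value $b$ of a variable $v$ is encoded by writing $1-b$ in position $\kappa(v)$ and $2$ elsewhere.

If $v$ occurs in $C$, these two blocks differ everywhere when the answers give $v$ the same value, and they agree in one position otherwise.

\paragraph{The system.}
Let $A$ be the set of $\ell$-tuples of clauses and $B$ the set of $\ell$-tuples of variables. Two tuples are adjacent if they are incident in every coordinate, so $|E|=|E_0|^\ell$. The address of a tuple is the concatenation of its $\ell$ address blocks. Its list consists of all concatenations of label blocks of its entries. Thus $k=11w\ell$ and $d=11\ell$. The size and the construction time are $N^{O(\ell)}=m^{O(\rho)}$.

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
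Adjacent tuples have addresses that differ everywhere, and a satisfying assignment gives a perfect labeling. Assume now that the regular formula is $\eta$-unsatisfiable.

Given a set $X$ of positions, call an address block \emph{crowded} if $X$ contains at least $w/4$ of its positions. Let $\calM$ consist of the sets $X$ that have at least $\beta\ell/\log N$ crowded blocks, or contain at least $\beta\ell$ label positions. This family is increasing.

We bound $\mu(\calM)$ by three applications of \eqref{eq:tail}. Since $44e/q\le1/2$, a given block is crowded with probability at most $2^{-w/4}\le N^{-2}$. Since $e\log N/(\beta N^2)\le1/N$, at least $\beta\ell/\log N$ blocks are crowded with probability at most $N^{-\beta\ell/\log N}=2^{-\beta\ell}$. Since $11e/(\beta q)\le1/2$, the condition on label positions holds with probability at most $2^{-\beta\ell}$. Hence $\mu(\calM)\le2^{1-\beta\ell}\le2^{-\rho}$.

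Fix a labeling $\sigma$, and read it as a list of answers for each tuple. For a useful pair of tuples, let $S_1$ be the set of coordinates in which the clause and the variable are not incident. Let $S_2$ be the set of coordinates in which they are incident but the answers conflict. Each coordinate in $S_1$ gives a crowded block, and each coordinate in $S_2$ gives an agreement in a label position. Therefore
\[
|S_1|<\beta\ell/\log N,\qquad |S_2|<\beta\ell .
\]
There are at most $2^{2H(\beta)\ell}$ choices of $(S_1,S_2)$. Fix one, and let $\ell'=\ell-|S_1|-|S_2|\ge(1-2\beta)\ell$. The number of ways to choose the clauses and variables in the coordinates $S_1\cup S_2$ is at most
\[
(N|E_0|)^{|S_1|}\,|E_0|^{|S_2|}\le2^{\beta\ell}\,|E_0|^{\ell-\ell'} .
\]
Once these are fixed, $\sigma$ gives a strategy for the $\ell'$-fold repeated game on the remaining coordinates. A useful pair with this $(S_1,S_2)$ is a question pair on which the strategy wins. By Theorem~\ref{thm:raz} there are at most $2^{-c_\eta\ell'}|E_0|^{\ell'}$ of them.

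Multiplying these bounds and using \eqref{eq:beta}, the number of useful pairs is at most
\[
2^{(2H(\beta)+\beta-c_\eta(1-2\beta))\ell}\,|E_0|^\ell\le2^{-\beta\ell}|E|\le2^{-\rho}|E| .
\]
So the system is $2^{-\rho}$-sound.
\end{proof}

\section{Computing a dense string system}\label{sec:dense}

It remains to prove Lemma~\ref{lem:dense}. We use a form of birthday repetition \cite{AIM14,MR17}, in which two players independently receive large sets of variables. The soundness proof compares one set with several others at once. This follows the biclique-counting idea of Manurangsi \cite{Man17}, but the argument below is self-contained.

Split each color class of variables into \emph{blocks} of size $K$, adding dummy variables to fill the last block of each class. Let $d$ be the number of blocks. For large $N$ we have $N/K\le d\le2N/K$. The three variables of a clause lie in different blocks, and each block meets at most $5K$ clauses. Put
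\[
j=\lceil K(\ln K+40/\eta)\rceil,\qquad \gamma=\frac{\eta}{120K^3j},
\]
and let $q$ be the least prime that is at least $\max\{2K,\,2e/\gamma\}$. Then $q\le K^{O(1)}$, where the hidden constant depends only on $\eta$.

A \emph{transversal} is a set containing one variable from each block. A \emph{local solution} on a transversal is an assignment to its variables that satisfies every clause contained in it. If some transversal has no local solution, we report that $\phi$ is unsatisfiable.

Otherwise, let $A$ and $B$ be two copies of the set of all $K^d$ transversals, and let $E=A\times B$. We use no addresses, so $k=0$. The list of a transversal encodes its local solutions, with one position for each block. Number the variables of each block $0,\ldots,K-1$. If the chosen variable has number $a$ and value $b$, we write the symbol $2a+b$ on the side $A$, and the symbol $2a+(1-b)$ on the side $B$. Two labels on opposite sides then agree in a position exactly when they \emph{conflict} there, that is, when they give the same variable different values.

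\begin{proof}[Proof of Lemma~\ref{lem:dense}]
The restrictions of a satisfying assignment form a perfect labeling. Assume now that $\phi$ is $\eta$-unsatisfiable. Let $\calM$ consist of all sets of at least $\gamma d$ positions. By \eqref{eq:tail}, $\mu(\calM)\le2^{-\gamma d}$. A pair is useful exactly when its labels have fewer than $\gamma d$ conflicts.

Fix a labeling $\sigma$, and let $p$ be the fraction of useful pairs. Choose $u_1,\ldots,u_j\in A$ and $v\in B$ independently and uniformly. By convexity, all the pairs $(u_i,v)$ are useful with probability at least $p^j$. We bound this probability from above.

Call a block \emph{complete} if each of its variables belongs to some $u_i$. Each block fails to be complete with probability at most $Ke^{-j/K}\le e^{-40/\eta}$, independently of the others. By a union bound over sets of blocks, the probability that at least $\eta d/20$ blocks are incomplete is at most $2^de^{-2d}\le2^{-d}$. Fix $u_1,\ldots,u_j$ for which fewer than $\eta d/20$ blocks are incomplete.

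Define an assignment $\tau$ as follows. A variable takes the value given to it by $\sigma(u_i)$, for the first $u_i$ that contains it, and the value $0$ if there is no such $u_i$. The formula has $5N/3\ge Kd/2$ clauses, so $\tau$ violates at least $\eta Kd/2$ of them. At most $5K\cdot\eta d/20=\eta Kd/4$ clauses meet an incomplete block. So at least $\eta Kd/4$ violated clauses meet only complete blocks. A clause shares a block with at most $15K$ clauses, counting itself. We can therefore greedily select at least $\eta d/60$ of these violated clauses so that no two selected clauses meet the same block.

Each selected clause is contained in $v$ with probability $K^{-3}$, and these events are independent. By the Chernoff bound, except with probability $\exp(-\eta d/(480K^3))$, the transversal $v$ contains at least $\eta d/(120K^3)=j\gamma d$ selected clauses.

Suppose that it does. The local solution $\sigma(v)$ satisfies these clauses and $\tau$ violates them. So $\sigma(v)$ differs from $\tau$ on at least $j\gamma d$ variables, which lie in distinct complete blocks. Each of these variables gives a conflict between $\sigma(v)$ and some $\sigma(u_i)$. Hence some $u_i$ has at least $\gamma d$ conflicts with $v$, and the pair $(u_i,v)$ is not useful. We conclude that
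\[
p^j\le2^{-d}+\exp\!\left(-\frac{\eta d}{480K^3}\right).
\]
Since $j$ depends only on $K$ and $\eta$, there is a rational constant $0<c'\le\gamma$, depending only on $K$ and $\eta$, such that $p\le2^{-c'd}$ for all large $d$. Put $\rho=\lfloor c'd\rfloor$. The system is $2^{-\rho}$-sound, and for large $N$ we have $\rho\ge c_KN$ with $c_K=c'/(2K)$.

Finally, $\rho\le d$ and $|\calS|=2(Kq)^d$. So $2^\rho|\calS|$ and the construction time are at most $K^{O(d)}=2^{O(N\log K/K)}$, as the lemma claims.
\end{proof}

\end{document}
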